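\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{teo}{Theorem}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{propos}[teo]{Proposition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{defi}[teo]{Definition}
\newtheorem{exa}[teo]{Example}
\newtheorem{obs}[teo]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Lk}{\mathcal L}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Xc}{\mathcal X}
\newcommand{\bla}{{\boldsymbol\lambda}}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\br}{\mathsf c}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mob}{mob}
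\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\hk}{hk}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Cabled Yokonuma--Hecke algebras, wild character varieties\\
and the framed LMOV conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We compute the traces of braids in the analogue of the Yokonuma--Hecke algebra in which the
diagonal torus is replaced by a Levi subgroup. We use them to count Stokes filtered local systems
with generic formal monodromy, in any genus and for arbitrary positive braids. From the count we
derive an integrality Theorem for the Hecke algebra characters of cabled braids. It contains the
framed Labastida--Mari\~no--Ooguri--Vafa conjecture for all links. Finally, we prove the Hecke
lifting conjecture and the congruence skein relations of Chen, Liu, Peng and Zhu.
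\end{abstract}

\noindent MSC2020: 20C08, 57K14, 20C33, 14M35.

\section{Introduction}

The subject of this paper is the relation between the finite general linear groups and the
HOMFLYPT polynomial. We show that it accounts for the integrality properties of the coloured
HOMFLYPT invariants that were predicted by topological string theory.

\medskip
The Yokonuma--Hecke algebra is the Hecke algebra of $GL_N(\FF)$, for a finite field $\FF$, with
respect to the unitriangular group. By results of Lusztig \cite{L1} and of Jacon and Poulain
d'Andecy \cite{JPA}, it is a sum of matrix algebras over tensor products of Iwahori--Hecke
algebras, with one tensor factor for each character of $\FF^\times$. Espinoza and Ryom-Hansen
\cite{ER} found another proof of this, together with a cellular basis from which they recovered
Lusztig's idempotent presentation. On the side of knot theory, the invariant $\Theta$ of the
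algebra is correspondingly a sum of products of HOMFLYPT polynomials of sublinks, see \cite{CJKL}
and \cite{PW}.

\medskip
This last fact is usually taken to mean that finite fields give nothing new about knots. Our
point of view is that such a formula constrains the HOMFLYPT polynomial, because one of its sides
counts something. The constraint becomes strong when the strands carry vector spaces of arbitrary
dimension instead of lines. The characters of $\FF^\times$ are then replaced by all cuspidal
representations, and a cuspidal representation of $GL_d(\FF)$ contributes coloured invariants
in the variable $q^d$.

\medskip
The same substitutions $q\mapsto q^d$ occur in the conjecture of Labastida, Mari\~no, Ooguri and
Vafa, \cite{OV}, \cite{LMV}. It says that the plethystic logarithm of the generating series of all
coloured HOMFLYPT invariants of a link is, after an explicit change of variables, governed by
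integers, finitely many in each degree. Mari\~no and Vafa \cite{MV} extended the conjecture to
links with an arbitrary framing. For the zero framing a proof was published by Liu and Peng
\cite{LP}. The framed conjecture has, as far as we know, remained open, and already the framed
unknot leads to delicate arithmetic, see \cite{LuZ}. Chen, Liu, Peng and Zhu \cite{CLPZ} extracted
from it two further conjectures, the Hecke lifting conjecture and the congruence skein relations,
and verified them in special cases.

\medskip
Our main result, Theorem \ref{main}, is an integrality Theorem for a series attached to a surface
of any genus with an arbitrary braid on each boundary circle. The case of an annulus is a version
of the conjecture for closed braids in the solid torus. By specializing it we obtain the framed
conjecture for every link (Theorem \ref{lmov}), and then the conjectures of Chen, Liu, Peng and
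Zhu (Corollary \ref{cong}). The proof does not use \cite{LP}.

\medskip
For positive braids we also identify the integers. By Theorem \ref{count} they give the number of
points of a moduli space of Stokes filtered local systems, so that we obtain a formula for generic
wild character varieties of $GL_N$ of any irregular type, ramified or not. The tame case is due to
Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}. Hausel, Mereb and Wong \cite{HMW} treated
regular unramified irregular types, by means of the Yokonuma--Hecke algebra. A link between
ramified types and the invariants of torus knots was conjectured in \cite{CDDNP}, at the finer
level of mixed Hodge polynomials, which we do not reach here.

\medskip
Several ingredients are borrowed. The braiding on the representations of the groups $GL_N(\FF)$
is due to Joyal and Street \cite{JS}, and its description on cuspidal representations goes back
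to Howlett and Lehrer \cite{HL}. For recent work on Radon transforms for $GL_N(\FF)$, see
\cite{MY}. The idea that generic eigenvalues pick out a plethystic logarithm comes from
\cite{HRV} and \cite{HLRV}. Point counts were related to HOMFLYPT invariants by Shende, Treumann
and Zaslow \cite{STZ} in rank one and by Leverson and Rutherford \cite{LR} in higher rank. An
integrality Theorem of the same shape as ours, for the series of \cite{HLRV}, was proved by
Mellit \cite{Me} with other methods.

\medskip
The paper has three parts. The first, sections 2 and 3, is representation theory and ends with a
trace formula for positive braids. The second, section 4, turns this formula into a point count.
In the third, sections 5 and 6, we pass from positive braids to all braids by an interpolation
argument and deduce the conjectures.

\section{Notation and basic concepts}

In this section we introduce the generating series that we are going to study.

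\medskip
Let $q$ and $a$ be indeterminates and put $\{n\}:=q^n-q^{-n}$, $z:=\{1\}$ and $[n]:=\{n\}/z$. The
ring $\ZZ[z^2]$ consists of the elements of $\ZZ[q^{\pm2}]$ fixed by $q\mapsto q^{-1}$.

We follow \cite{Mac} for symmetric functions and use plethystic notation. Thus $f[X/z]$, $f[1/z]$
and $f[-X]$ are obtained from $f$ by sending the power sum $p_n$ to $p_n(X)/\{n\}$, $1/\{n\}$ and
$-p_n(X)$. If $\lambda'$ is the conjugate of the partition $\lambda$, and $\ct$ and $\hk$ denote
content and hook length, then
\begin{equation}\label{hook}
s_{\lambda'}[X]=(-1)^{|\lambda|}s_\lambda[-X],\qquad
D_\lambda:=s_{\lambda'}[1/z]=\prod_{b\in\lambda}\frac{q^{-\ct(b)}}{\{\hk(b)\}}.
\end{equation}
For $X=(x_1,x_2,\ldots)$ we have, in terms of Littlewood--Richardson coefficients,
\begin{equation}\label{LRrule}
s_{\mu'}[X/z]=\sum_{\kappa^1,\kappa^2,\ldots}c^{\mu}_{\kappa^1\kappa^2\cdots}
\prod_jD_{\kappa^j}\,x_j^{|\kappa^j|}.
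\end{equation}

We shall work with finitely many alphabets $X_i=(x_{i1},x_{i2},\ldots)$, $i\in I$. A
\emph{dimension vector} is a finitely supported family $\alpha=(\alpha_{ij})$ of nonnegative
integers. We order dimension vectors entrywise, and write $[x^\alpha]F$ for the coefficient of
$x^\alpha:=\prod x_{ij}^{\alpha_{ij}}$ in a series $F$. Let $\psi_d$ be the ring homomorphism
that raises $q$, $a$ and every $x_{ij}$ to the $d$'th power. If $F$ has constant term $1$, its
\emph{plethystic logarithm} is
\[
\Log F:=\sum_{d\ge1}\frac{\mob(d)}{d}\,\psi_d(\log F),\qquad\text{so that}\qquad
\log F=\sum_{d\ge1}\frac1d\,\psi_d(\Log F).
\]
Here $\mob$ is the M\"obius function. If the coefficients of $F$ lie in $\ZZ((q))$, then so do
those of $\Log F$. Indeed, $F$ can be written as $\prod(1-q^nx^\alpha)^{-c_{n,\alpha}}$ with
integer exponents, and then $\Log F=\sum c_{n,\alpha}q^nx^\alpha$.

\medskip
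Let $H_n(q)$ be the Iwahori--Hecke algebra of the symmetric group over $\QQ(q)$, with quadratic
relation $T_i^2=1+zT_i$. Let $\Hc(q)$ be the \emph{Hecke category}, that is the additive and
idempotent complete braided category generated by one object whose $n$'th tensor power has
endomorphism algebra $H_n(q)$, the braiding being given by the $T_i$. It is semisimple. Its simple
objects $S_\lambda$ are indexed by partitions, with $S_{(n)}$ corresponding to $T_i\mapsto q$, and
their tensor products obey the Littlewood--Richardson rule. For a real number $v>1$ we write
$H_n(v)$ and $\Hc(v)$ for the corresponding objects over $\CC$. They arise by specialization,
since the seminormal idempotents have poles only at roots of unity.

Let $\beta$ be a braid on $m$ strands. We write $I(\beta)$ for the set of components of its
closure, $i(j)$ for the component through the $j$'th position, and $m_i$ for the number of
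strands of the component $i$. If each component $i$ is replaced by $n_i$ parallel copies, a word
for $\beta$ becomes a word with a certain number $\cro(\beta,\vec n)$ of crossings. The number of
self-crossings of the component $i$ has the parity of $m_i-1$, and two different components cross
an even number of times. Hence
\begin{equation}\label{parity}
\cro(\beta,\vec n)\equiv\sum_i(m_i-1)n_i\pmod2.
\end{equation}

\begin{defi}
For a partition $\lambda$ and a family of partitions $\vec\mu=(\mu^i)_{i\in I(\beta)}$, we let
$W_{\lambda,\vec\mu}(\beta;q)$ be the trace of $\beta$ on
$\Hom(S_{\mu^{i(1)}}\otimes\cdots\otimes S_{\mu^{i(m)}},S_\lambda)$.
\end{defi}

This trace vanishes unless $|\lambda|=\sum_im_i|\mu^i|$. It is the value of the irreducible
character $\lambda$ of the Hecke algebra on the cable of $\beta$, multiplied by primitive
idempotents of types $\mu^{i(1)},\ldots,\mu^{i(m)}$. We need three of its properties.

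\begin{lem}\label{W}
\begin{itemize}
\item[(1)] $W_{\lambda,\vec\mu}(\beta;q)\in\ZZ[q^{\pm1}]$.
\item[(2)] $W_{\lambda,\vec\mu}(\beta;-q)=(-1)^{\sum_i(m_i-1)|\mu^i|}W_{\lambda,\vec\mu}(\beta;q)$
and $W_{\lambda,\vec\mu}(\beta;-q^{-1})=W_{\lambda',\vec\mu'}(\beta;q)$.
\item[(3)] Write $\beta=\sigma_{j_1}^{k_1}\cdots\sigma_{j_r}^{k_r}$ and put
$\beta(t):=\sigma_{j_1}^{k_1+2t}\cdots\sigma_{j_r}^{k_r+2t}$. There are finitely many
$A_n\in\QQ(q)$ such that $W_{\lambda,\vec\mu}(\beta(t);q)=\sum_nA_n(q)q^{nt}$ for all $t\in\ZZ$.
\end{itemize}
\end{lem}

\begin{proof}
By quantum Schur--Weyl duality, the coefficients of
$\sum_\lambda W_{\lambda,\vec\mu}\,s_\lambda(y_1,\ldots,y_N)$ are the traces of $\beta$ on the
weight spaces of a tensor product of simple $U_q(\mathfrak{gl}_N)$-modules. The $R$-matrix and
its inverse preserve the tensor products of the $\ZZ[q^{\pm1}]$-forms of these modules, see
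\cite[Chapters 24 and 32]{L2}. Taking $N$ large we get (1).

The automorphism $(q,T_i)\mapsto(-q,-T_i)$ fixes the Jucys--Murphy elements and their eigenvalues
$q^{2\ct(b)}$. It therefore preserves the labels of the simple modules, and it multiplies the
cabled braid by the sign given by (\ref{parity}). The automorphism $(q,T_i)\mapsto(-q^{-1},T_i)$
fixes all braids and inverts these eigenvalues, so it conjugates the labels. This gives (2).

The square of the braiding acts on the $S_\kappa$-isotypic part of $S_\mu\otimes S_\nu$ as
$q^{2(\ct(\kappa)-\ct(\mu)-\ct(\nu))}$, where $\ct(\kappa)$ is the sum of the contents of
$\kappa$. Inserting this decomposition at each letter of $\beta$ we get (3).
\end{proof}

We now come to the main object of the paper.

\begin{defi}\label{Omega}
For a braid $\beta$ and a partition $\lambda$ let
\[
\Omega_\lambda(\beta):=\sum_{\vec\mu}W_{\lambda,\vec\mu}(\beta;q)
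\prod_{i\in I(\beta)}s_{(\mu^i)'}[X_i/z].
\]
Let $g\ge0$ and $k\ge1$, let $\beta_1,\ldots,\beta_k$ be braids, on any numbers of strands, and
let $I$ be the disjoint union of the $I(\beta_b)$. We define
\[
\Omega:=\sum_\lambda D_\lambda^{\,2-2g-k}\prod_{b=1}^k\Omega_\lambda(\beta_b),
\qquad \HH_\alpha:=z^2\,[x^\alpha]\Log\Omega\in\QQ(q).
\]
\end{defi}

For a dimension vector $\alpha$ we always put $n_i:=\sum_j\alpha_{ij}$. We say that $\alpha$ has
\emph{rank} $N$ if $\sum_{i\in I(\beta_b)}m_in_i=N$ for every $b$. Only vectors having a rank
occur in $\Omega$, and so $\HH_\alpha=0$ unless $\alpha$ has a rank $N\ge1$.

\medskip
Let finally $\Lk$ be a framed oriented link in $S^3$, with framings $w_i$. It is the closure of a
braid $\beta$ with the blackboard framing, since Markov stabilizations change the framing of any
chosen component by $\pm1$. Its \emph{framed coloured HOMFLYPT invariants} are
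\begin{equation}\label{homfly}
\Pc_{\vec\mu}(\Lk)=\sum_\lambda W_{\lambda,\vec\mu}(\beta;q)\,s_\lambda\big[(a-a^{-1})/z\big],
\end{equation}
see \cite{LZ}, where the dependence on the framing is removed by a monomial factor. If all
colours are $(1)$, this is the invariant $\Pc$ with $\Pc(\Lk_+)-\Pc(\Lk_-)=z\Pc(\Lk_0)$ for which
a positive curl contributes $a$ and a split unknot contributes $(a-a^{-1})/z$. The series of
\cite{MV} and \cite{CLPZ} is
\begin{equation}\label{Z}
Z_\Lk:=\sum_{\vec\mu}(-1)^{\sum_iw_i|\mu^i|}\,\Pc_{\vec\mu}(\Lk)\prod_is_{\mu^i}(X_i).
\end{equation}

\section{Braids in the cabled Yokonuma--Hecke algebra}

The goal of this section is to express the traces of braids on representations of the finite
general linear groups in terms of the $W_{\lambda,\vec\mu}$. Here and in the next section $\FF$
is a finite field of characteristic $p$, and $q$ is specialized to the positive square root of
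$|\FF|$. All representations are complex.

\medskip
Let $G_N:=GL_N(\FF)$. For a composition $\nu$ of $N$, possibly with zero parts, let
$P_\nu=L_\nu U_\nu$ be the block upper triangular subgroup with its Levi decomposition, and let
$e_\nu\in\CC G_N$ be the averaging idempotent of $U_\nu$. We call $e_\nu\CC G_Ne_\nu$ the
\emph{cabled Yokonuma--Hecke algebra}. For $\nu=(1^N)$ it is the usual one. Harish-Chandra
induction
\[
\rho_1\circ\cdots\circ\rho_m:=\CC G_Ne_\nu\otimes_{\CC L_\nu}(\rho_1\boxtimes\cdots\boxtimes\rho_m)
\]
makes the direct sum $\Cc$ of the categories of representations of all $G_N$ into a monoidal
category. For a representation $\rho$ of $G_n$ we put $D(\rho):=q^{n^2}\dim\rho/|G_n|$. Since
$|U_{(n,n')}|=q^{2nn'}$, we have $D(\rho\circ\rho')=D(\rho)D(\rho')$. If $\rho$ is irreducible, we
write $\omega_\rho$ for its central character.

Let $\Phi$ be the set of irreducible cuspidal representations $\pi$ of the groups $G_d$,
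$d=d(\pi)\ge1$. By Green's Theorem \cite{Gr}, those of $G_d$ are indexed by the Galois orbits of
size $d$ of characters $\theta$ of the multiplicative group of the extension of $\FF$ of degree
$d$. Moreover $\omega_\pi=\theta|_{\FF^\times}$ and $\dim\pi=\prod_{0<j<d}(q^{2j}-1)$, that is
$D(\pi)=1/\{d\}$. The characters fixed by the Galois group over the subfield of degree $d/t$ are
those that factor through the norm to it, and this norm sends $\eta\in\FF^\times$ to $\eta^t$. By
M\"obius inversion we get
\begin{equation}\label{cuspsum}
\sum_{d(\pi)=d}\omega_\pi(\eta)=\frac1d\sum_{t\mid d,\ \eta^t=1}\mob(t)\,(q^{2d/t}-1).
\end{equation}

\subsection{The braiding.}
Let $\nu$ be a composition, let $n:=\nu_j$ and $n':=\nu_{j+1}$, and let $\nu s_j$ be obtained by
exchanging these two parts. For an $n\times n'$ matrix $y$, let $B_j(y)\in G_N$ be the matrix that
agrees with
\[
\begin{pmatrix}y&1_n\\1_{n'}&0\end{pmatrix}
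\]
on the blocks $j$ and $j+1$, and with the identity elsewhere. We define
\begin{equation}\label{Rj}
R_j:=q^{nn'}e_\nu B_j(0)\,e_{\nu s_j}=q^{-nn'}\sum_yB_j(y)\,e_{\nu s_j}.
\end{equation}
The two expressions agree, because $U_\nu$ is the product of its $(j,j+1)$ block with a subgroup
of $U_{\nu s_j}$ that is normalized by $B_j(0)$. For representations $\rho$ of $G_n$ and $\rho'$
of $G_{n'}$ we obtain a natural map
\[
\br:\rho\circ\rho'\to\rho'\circ\rho,\qquad x\otimes v\otimes v'\mapsto xR_1\otimes v'\otimes v.
\]
For three blocks, $B_1(y)B_2(y')$ and $B_2(y')B_1(y)$ are the matrices of the above form that move
one block past the union of the two others. Hence $\br$ satisfies the two hexagon identities. Up
to the factor $q^{-nn'}$ it is the braiding of \cite{JS}.

The next Lemma and Proposition are essentially contained in \cite{HL} and \cite{JS}. We include
the proofs, since we depend on the exact signs and labels.

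\begin{lem}\label{quad}
Let $\pi,\pi'\in\Phi$. On $\pi\circ\pi'$ we have $\br^2=1$ if $\pi\ne\pi'$, and
$\br^2=1+\omega_\pi(-1)\{d\}\,\br$ if $\pi=\pi'$ has degree $d$.
\end{lem}

\begin{proof}
Let $n,n'$ be the degrees and $e:=e_{(n,n')}$. By (\ref{Rj}), $\br^2$ is given by the element
$\sum_ye\,\bar u(y)\,e$, where $\bar u(y):=\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$
and $y$ runs over the $n'\times n$ matrices. The term $y=0$ is the identity.

Suppose that $y$ is neither zero nor invertible. For any $n\times n'$ matrix $x$ we have
\[
\bar u(y)^{-1}\begin{pmatrix}1&x\\0&1\end{pmatrix}\bar u(y)
=\begin{pmatrix}1+xy&x\\-yxy&1-yx\end{pmatrix}.
\]
If $y$ is not injective, we let $x$ run over the matrices with $yx=0$. The $1+xy$ then form the
unipotent radical of the stabilizer of $\ker y$ in $G_n$, and $e\bar u(y)e$ is invariant under
right multiplication by this group. As $\pi$ is cuspidal, the term acts as zero. If $y$ is not
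surjective, we argue in the same way with $xy=0$ and $\pi'$.

If $y$ is invertible, then $n=n'=d$ and $e\bar u(y)e=eB_1(0)e\,\diag(y,-y^{-1})$. These terms add
up to $q^{-d^2}R_1\sum_y\diag(y,-y^{-1})$. By Schur orthogonality the last sum acts on
$\pi\boxtimes\pi'$ as zero if $\pi\ne\pi'$. If $\pi=\pi'$ it acts as the flip multiplied by
$\omega_\pi(-1)|G_d|/\dim\pi=\omega_\pi(-1)q^{d^2}\{d\}$. The Lemma follows.
\end{proof}

For $d=1$ this is, up to the sign, the quadratic relation in the idempotent presentation of the
Yokonuma--Hecke algebra given in section 4 of \cite{ER}. Every irreducible representation is a
summand of a product of cuspidal ones, and so the Lemma also shows that $\br$ is invertible. Thus
$\Cc$ is a braided category.

Let $\Hc_\pi$ be the category $\Hc(q^{d(\pi)})$, with the braiding between objects of degrees $n$
and $n'$ multiplied by $\omega_\pi(-1)^{nn'}$. A \emph{multipartition} is a function $\bla$ from
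$\Phi$ to partitions, almost all of whose values are empty.

\begin{propos}\label{dec}
The braided category $\Cc$ is equivalent to the restricted tensor product of the $\Hc_\pi$,
$\pi\in\Phi$. If $V_\bla$ is the irreducible representation corresponding to
$\boxtimes_\pi S_{\bla(\pi)}$, then
\begin{equation}\label{degree}
\omega_{V_\bla}=\prod_\pi\omega_\pi^{|\bla(\pi)|},\qquad
D(V_\bla)=\prod_\pi D_{\bla(\pi)}(q^{d(\pi)}).
\end{equation}
\end{propos}

\begin{proof}
Let $\pi\in\Phi$ have degree $d$, and let $\Cc_\pi$ consist of the sums of summands of the powers
$\pi^{\circ n}$. By Lemma \ref{quad} there is a homomorphism $H_n(q^d)\to\End(\pi^{\circ n})$
sending $T_j$ to $\omega_\pi(-1)$ times the braiding of the factors $j$ and $j+1$. Put
$P:=P_{(d^n)}$. The space $\pi^{\circ n}$ is a direct sum of subspaces indexed by the cosets
$xP$. By (\ref{Rj}), $T_w$ maps the subspace of $xP$ into those of the cosets in $xP\dot wP$,
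where $\dot w$ is the block permutation matrix obtained by multiplying the $B_j(0)$ along a
reduced word. These double cosets are distinct, so the images of the $T_w$ are linearly
independent. Since $\dim\End(\pi^{\circ n})=n!$ by the Mackey formula, the homomorphism is
bijective. Hence $\Cc_\pi\simeq\Hc_\pi$ as braided categories.

By Lemma \ref{quad} and the hexagon identities, $\br^2=1$ between objects of $\Cc_\pi$ and
$\Cc_{\pi'}$ for $\pi\ne\pi'$. The product $\circ$ is therefore a braided monoidal functor from the
tensor product of the $\Cc_\pi$ to $\Cc$. By Harish-Chandra theory it is bijective on simple
objects, see \cite[\S9]{Ze}, and so it is an equivalence.

The formula for the central character is clear. The above description shows that $T_w$ has trace
zero on $\pi^{\circ n}$ for $w\ne1$. The character of $H_n(q^d)$ on $\pi^{\circ n}$ is thus
$\dim\pi^{\circ n}$ times the standard symmetrizing trace. By Steinberg's formula for the generic
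degrees \cite[\S10.5]{GP}, the irreducible character $\lambda$ has weight $\{d\}^nD_\lambda(q^d)$
in that trace. Since $D(\pi^{\circ n})=\{d\}^{-n}$, the constituent labelled by $\lambda$ has
$D=D_\lambda(q^d)$. The general case follows because $D$ is multiplicative.
\end{proof}

\subsection{The trace formula.}
Let $\beta=\sigma_{j_1}\cdots\sigma_{j_r}$ be a positive word on $m$ strands, let $n_i\ge0$ for
$i\in I(\beta)$, and put $\nu:=(n_{i(1)},\ldots,n_{i(m)})$ and $N:=\sum_im_in_i$. We form the
products
\[
B_\beta(\vec y):=B_{j_1}(y_1)\cdots B_{j_r}(y_r),\qquad
R_\beta:=R_{j_1}\cdots R_{j_r}\in e_\nu\CC G_Ne_\nu,
\]
where the $t$'th factor is taken with respect to $\nu s_{j_1}\cdots s_{j_{t-1}}$, and where
$R_\beta:=e_\nu$ if $r=0$. By (\ref{Rj}),
\begin{equation}\label{sumB}
\sum_{\vec y}B_\beta(\vec y)\,e_\nu=q^{\cro(\beta,\vec n)}R_\beta.
\end{equation}
For $l\in L_\nu$ the matrix $h:=B_\beta(0)\,l$ permutes cyclically the $m_i$ blocks that belong to
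the component $i$. We mark one of them and let $h_i(l)\in G_{n_i}$ be the restriction to it of
$(-1)^{m_i-1}h^{m_i}$. Up to sign, $h_i(l)$ is a product of the corresponding $m_i$ blocks of
$l$. The sign has been chosen so that
\begin{equation}\label{deth}
\det h=\prod_i\det h_i(l).
\end{equation}

\begin{teo}\label{trace}
Let $\chi_\bla$ be the character of the representation $V_\bla$ of $G_N$. For $l\in L_\nu$ we have
\[
\chi_\bla(R_\beta\,l)=\sum_{\vec\bmu}\ \prod_{\pi\in\Phi}
W_{\bla(\pi),\vec\bmu(\pi)}(\beta;q^{d(\pi)})\ \prod_{i\in I(\beta)}\chi_{\bmu^i}(h_i(l)),
\]
where $\bmu^i$ runs over the labels of the irreducible representations of $G_{n_i}$.
\end{teo}

\begin{proof}
By Frobenius reciprocity we have a decomposition
\[
e_\nu V_\bla=\bigoplus_{\rho_1,\ldots,\rho_m}
\Hom(\rho_1\circ\cdots\circ\rho_m,V_\bla)\otimes(\rho_1\boxtimes\cdots\boxtimes\rho_m)
\]
over irreducible $\rho_j$. By the definition of $\br$, the element $R_\beta$ acts as the braid
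$\beta$ on the first factor and by permuting the $\rho_j$ on the second. A summand contributes to
the trace only if the $\rho_j$ are constant on components, say $\rho_j=V_{\bmu^{i(j)}}$.

On the second factor $R_\beta l$ then acts as the block monomial matrix $h$. Its trace there is
\[
\prod_i\chi_{\bmu^i}\big((-1)^{m_i-1}h_i(l)\big)=\varepsilon\prod_i\chi_{\bmu^i}(h_i(l)),
\qquad\varepsilon:=\prod_\pi\omega_\pi(-1)^{\sum_i(m_i-1)|\bmu^i(\pi)|},
\]
by (\ref{degree}). By Proposition \ref{dec}, the first factor is a tensor product over $\pi$ of
morphism spaces in the $\Hc_\pi$, and $\beta$ acts on it factor by factor. In view of
(\ref{parity}) its trace is $\varepsilon\prod_\pi W_{\bla(\pi),\vec\bmu(\pi)}(\beta;q^{d(\pi)})$.
The two signs cancel and the Theorem is proved.
\end{proof}

\begin{obs}
If all $n_i=1$, then $\vec\bmu$ is a colouring of the components by characters of $\FF^\times$,
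and the product over $\pi$ is a product of Hecke algebra characters of the monochromatic
subbraids. This is the formula behind the description of $\Theta$ in \cite{PW}.
\end{obs}

\section{Counting Stokes filtered local systems}

In this section we show that, for positive braids, $\HH_\alpha$ counts the points of a moduli
space.

\medskip
Let $E$ be a finite dimensional vector space over any field. By a flag we mean a chain
$0=F_0\subseteq F_1\subseteq\cdots\subseteq F_m=E$, repetitions being allowed. Two flags $F$ and
$F'$ are \emph{$j$-transverse} if $F_t=F'_t$ for $t\neq j$ and
\[
F_{j+1}/F_{j-1}=F_j/F_{j-1}\oplus F'_j/F_{j-1}.
\]
In that case there is a canonical isomorphism $\gr F'\to\gr F$, which exchanges the degrees $j$
and $j+1$.

\begin{defi}
Let $\beta=\sigma_{j_1}\cdots\sigma_{j_r}$ be a positive word and let $M\in GL(E)$. A
\emph{$\beta$-filtration} of $(E,M)$ is a sequence of flags $F^0,\ldots,F^r$ such that $F^{t-1}$
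and $F^t$ are $j_t$-transverse and $F^r=MF^0$. Let $h$ be the automorphism
\[
\gr F^0\xrightarrow{\ M\ }\gr F^r\longrightarrow\cdots\longrightarrow\gr F^0.
\]
The \emph{formal monodromy} $h_i$ of $i\in I(\beta)$ is the restriction of $(-1)^{m_i-1}h^{m_i}$
to the marked summand of $\gr F^0$ belonging to $i$.

Let $\alpha$ be a dimension vector and let $\eta=(\eta_{ij})$ be a family of nonzero scalars. A
\emph{$\beta$-structure of type $(\alpha,\eta)$} on $(E,M)$ is a $\beta$-filtration together with,
for each $i\in I(\beta)$, an $h_i$-stable flag in the marked summand, such that its $j$'th quotient
has dimension $\alpha_{ij}$ and $h_i$ acts on this quotient as $\eta_{ij}$.
\end{defi}

Let us describe this in coordinates. Suppose that $F^0$ is the standard flag of type $\nu$. The
flags that are $j$-transverse to it are the images of the standard flag of type $\nu s_j$ under the
$B_j(y)$, each occurring once. In the basis formed by the columns of $B_j(y)$, the canonical
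isomorphism has matrix $B_j(0)$. It follows that the pairs consisting of a matrix $M$ and a
$\beta$-filtration beginning with $F^0$ correspond bijectively to the triples $(\vec y,l,u)$ with
$l\in L_\nu$ and $u\in U_\nu$, via
\begin{equation}\label{coord}
M=B_\beta(\vec y)\,l\,u,\qquad h=B_\beta(0)\,l,\qquad h_i=h_i(l).
\end{equation}
Since $\det B_j(y)$ does not depend on $y$, we get from (\ref{deth}) that
\begin{equation}\label{detM}
\det M=\prod_{i\in I(\beta)}\prod_j\eta_{ij}^{\alpha_{ij}}
\end{equation}
whenever $(E,M)$ has a $\beta$-structure of type $(\alpha,\eta)$.

\medskip
We now return to the field $\FF$. We write $\eta^\gamma:=\prod\eta_{ij}^{\gamma_{ij}}$, and for
$\pi\in\Phi$ of degree $d$ we define a ring homomorphism $\psi_\pi$ to series with complex
coefficients by
\[
\psi_\pi\big(A(q)\,x^\gamma\big):=A(q^d)\,\omega_\pi(\eta^\gamma)\,x^{d\gamma}.
\]
It will only be applied to series whose coefficients have no real poles greater than $1$.

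\begin{lem}\label{local}
Let $\alpha$ be a dimension vector on $I(\beta)$ with $\sum_im_in_i=N$, and let $f(M)$ be the
number of $\beta$-structures of type $(\alpha,\eta)$ on $(\FF^N,M)$. Then
\[
\frac1{|G_N|}\sum_{M\in G_N}f(M)\chi_\bla(M)
=q^{\cro(\beta,\vec n)-\sum\alpha_{ij}^2}\ [x^\alpha]\prod_{\pi\in\Phi}
\psi_\pi\big(\Omega_{\bla(\pi)}(\beta)\big).
\]
\end{lem}

\begin{proof}
Put $\alpha^i:=(\alpha_{i1},\alpha_{i2},\ldots)$. For $h\in G_{n_i}$ let $\varphi_i(h)$ be the
number of $h$-stable flags of type $\alpha^i$ on whose quotients $h$ acts by the scalars
$\eta_{ij}$. The group $G_N$ permutes the possible $F^0$ transitively. By (\ref{coord}) and
(\ref{sumB}), the left hand side is therefore
\[
\frac1{|P_\nu|}\sum_{\vec y,l,u}\chi_\bla\big(B_\beta(\vec y)lu\big)\prod_i\varphi_i(h_i(l))
=\frac{q^{\cro(\beta,\vec n)}}{|L_\nu|}\sum_{l\in L_\nu}\chi_\bla(R_\beta l)
\prod_i\varphi_i(h_i(l)).
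\]
All fibres of the map $l\mapsto(h_i(l))_i$ onto $\prod_iG_{n_i}$ have the same size. In view of
Theorem \ref{trace}, it is now enough to show for each $i$ and each irreducible character
$\chi_\bmu$ of $G_{n_i}$ that
\begin{equation}\label{enough}
\frac1{|G_{n_i}|}\sum_h\varphi_i(h)\chi_\bmu(h)
=q^{-\sum_j\alpha_{ij}^2}\ [x^{\alpha^i}]\prod_\pi\psi_\pi\big(s_{\bmu(\pi)'}[X_i/z]\big).
\end{equation}
Let $\eta^i\in L_{\alpha^i}$ be the central element with blocks $\eta_{ij}$. The left hand side
of (\ref{enough}) is $\tr(\eta^i,e_{\alpha^i}V_\bmu)/|L_{\alpha^i}|$. By Frobenius reciprocity
this equals
\[
q^{-\sum_j\alpha_{ij}^2}\sum_{\rho_1,\rho_2,\ldots}
\dim\Hom(\rho_1\circ\rho_2\circ\cdots,V_\bmu)\prod_j\omega_{\rho_j}(\eta_{ij})D(\rho_j),
\]
where $\rho_j$ runs over the irreducible representations of $G_{\alpha_{ij}}$. By Proposition
\ref{dec} the multiplicity is a product over $\pi$ of Littlewood--Richardson coefficients. Hence
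(\ref{enough}) follows from (\ref{degree}) and (\ref{LRrule}).
\end{proof}

\begin{defi}
Let $g$ and $\beta_1,\ldots,\beta_k$ be as in Definition \ref{Omega}, with all $\beta_b$ positive
words, and let $\alpha$ have rank $N\ge1$. We let $\Xc_{\alpha,\eta}$ be the set of solutions in
$G_N$ of
\begin{equation}\label{surface}
[A_1,A_1']\cdots[A_g,A_g']\,M_1\cdots M_k=1,
\end{equation}
together with a $\beta_b$-structure of type $(\alpha,\eta)$ on $(\FF^N,M_b)$ for each $b$. The
group $PGL_N(\FF)$ acts on it. We call $\eta$ \emph{generic} if $\eta^\alpha=1$ and
$\eta^\gamma\neq1$ for $0<\gamma<\alpha$. We also put
\[
\delta_\alpha:=(2g-2+k)N^2+\sum_b\cro(\beta_b,\vec n)-\sum_{i,j}\alpha_{ij}^2+2.
\]
\end{defi}

We can now prove the main Theorem of this section.

\begin{teo}\label{count}
If $\eta$ is generic, then
\[
\frac{|\Xc_{\alpha,\eta}|}{|PGL_N(\FF)|}=q^{\delta_\alpha}\,\HH_\alpha(q).
\]
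\end{teo}

\begin{proof}
Let $f_b$ be the class function of Lemma \ref{local} for $\beta_b$. The formula of Frobenius for
the number of solutions of (\ref{surface}), see \cite[\S3]{HLRV}, gives
\[
\frac{|\Xc_{\alpha,\eta}|}{|G_N|}=\sum_\bla\Big(\frac{\dim V_\bla}{|G_N|}\Big)^{2-2g-k}
\prod_{b=1}^k\Big(\frac1{|G_N|}\sum_Mf_b(M)\chi_\bla(M)\Big).
\]
We insert Lemma \ref{local} and (\ref{degree}). The sum may then be extended to all
multipartitions, because only the labels for $G_N$ contribute to the coefficient of $x^\alpha$.
It factorizes over $\pi$, and we get
\begin{equation}\label{product}
\frac{|\Xc_{\alpha,\eta}|}{|G_N|}=q^{\delta_\alpha-2}\ [x^\alpha]\prod_{\pi\in\Phi}\psi_\pi(\Omega).
\end{equation}
Write $\log\Omega=\sum_{\gamma>0}u_\gamma(q)x^\gamma$. Then
\[
\log\prod_\pi\psi_\pi(\Omega)=\sum_{d\ge1}\sum_{\gamma>0}
\Big(\sum_{d(\pi)=d}\omega_\pi(\eta^\gamma)\Big)\,u_\gamma(q^d)\,x^{d\gamma}.
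\]
We compute modulo the monomials that do not divide $x^\alpha$, and so we may assume that
$d\gamma\le\alpha$. If $t$ divides $d$ and $\eta^{t\gamma}=1$, then $t\gamma=\alpha$ by
genericity, and hence $t=d$. By (\ref{cuspsum}), the inner sum is thus $(q^2-1)\mob(d)/d$ when
$d\gamma=\alpha$, and zero otherwise. The logarithm reduces to the single term
\[
(q^2-1)\sum_{d\gamma=\alpha}\frac{\mob(d)}d\,u_\gamma(q^d)\ x^\alpha
=(q^2-1)\,z^{-2}\,\HH_\alpha\,x^\alpha.
\]
The coefficient in (\ref{product}) is therefore $(q^2-1)z^{-2}\HH_\alpha$. Multiplying by
$|\FF^\times|=q^2-1=qz$ we obtain the Theorem.
\end{proof}

Genericity has a second consequence, and this is the source of integrality.

\begin{lem}\label{stab}
If $\eta$ is generic, then the stabilizers of the points of $\Xc_{\alpha,\eta}$ in $PGL_N(\FF)$ are
$p$-groups. In particular $q^{\delta_\alpha}\HH_\alpha(q)\in\ZZ[1/p]$.
\end{lem}

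\begin{proof}
Suppose that $\phi\in G_N$ fixes a point. Extend scalars to the algebraic closure of $\FF$ and let
$E'$ be a nonzero generalized eigenspace of $\phi$. The projection onto $E'$ is a polynomial in
$\phi$. It thus commutes with all matrices in (\ref{surface}) and preserves all flags, including
those in the marked summands. Hence all the data split as direct sums, and $E'$ carries a solution
of (\ref{surface}) with $\beta_b$-structures of type $(\gamma,\eta)$ for some
$0<\gamma\le\alpha$. Taking determinants in (\ref{surface}) and using (\ref{detM}), we find
$\eta^\gamma=1$. So $\gamma=\alpha$ and $\phi$ has only one eigenvalue. This eigenvalue is Galois
invariant and so lies in $\FF$. Therefore $\phi$ is a scalar multiple of a unipotent matrix, which
proves the first statement.

The quotient in Theorem \ref{count} is the sum, over the orbits, of the inverse orders of the
stabilizers. This gives the second statement.
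\end{proof}

\begin{obs}
An irregular class of meromorphic connections at a point of a curve determines a positive braid,
and its $\beta$-filtrations are the Stokes filtrations of Deligne and Malgrange, see \cite{Bo} and
\cite{STWZ}. If the $\beta_b$ arise in this way, and if for each $i$ the $\eta_{ij}$ are distinct,
then the quotient of $\Xc_{\alpha,\eta}$ by $PGL_N$ is the wild character variety with the
corresponding semisimple formal monodromy. The trivial braid on one strand gives a tame puncture.
If all braids are of this kind, Theorem \ref{count} is the point count of \cite{HLRV}. Allowing
also powers of the full twist with all $n_i=1$, we are in the situation of \cite{HMW}.
\end{obs}

\begin{exa}
Let $g=0$, $k=1$ and $\beta_1=\sigma_1^5$, and keep only one variable $x$. With $u:=q^2+q^{-2}$
one finds
\[
\Omega=1+\frac{u}{u-2}\,x+\frac{2u^3-5u+2}{(u-2)^2(u+2)}\,x^2+\cdots,\qquad
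z^2\Log\Omega=ux+ux^2+\cdots.
\]
We have $\delta_\alpha=2$ for both $\alpha=(1)$ and $\alpha=(2)$, and so both counts are
$|\FF|^2+1$. For $\alpha=(1)$ this is the number of points of the cubic surface of the first
Painlev\'e equation. The pole at $u=-2$ is removed by the term with $\psi_2$, which comes from the
cuspidal representations of $G_2$.
\end{exa}

\section{The integrality Theorem}

From now on $q$ is again an indeterminate. We first deal with positive braids.

\begin{propos}\label{positive}
If all $\beta_b$ are positive, then $\HH_\alpha\in\QQ[q^{\pm1}]$.
\end{propos}

\begin{proof}
We may assume that $\alpha$ has a rank $N\ge1$. Let $\Gamma$ be the free abelian group on the
support of $\alpha$, and let $n$ be the greatest common divisor of the $\alpha_{ij}$. Then
$\Gamma/\ZZ\alpha$ is the direct sum of $\ZZ/n$ and a free group, and the finitely many $\gamma$
with $0<\gamma<\alpha$ are nonzero in it. For a large prime $\ell$ there is therefore a
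homomorphism from $\Gamma/\ZZ\alpha$ to the cyclic group $\ZZ/n\times\ZZ/\ell$ that vanishes on
none of them. Hence a generic $\eta$ exists in every finite field $\FF$ such that $n\ell$ divides
$|\FF^\times|$. Fixing a prime $p$ that does not divide $n\ell$, we conclude from Lemma \ref{stab}
that
\[
\HH_\alpha(p^j)\in\ZZ[1/p]\qquad\text{for infinitely many }j\ge1.
\]

Write $\HH_\alpha=q^sA/B$, where $A,B\in\ZZ[q]$ are coprime in $\QQ[q]$ and $B(0)\ne0$. The ideal
of $\ZZ[q]$ generated by $A$ and $B$ contains an integer $C\ne0$. For $j$ as above, the part of
$B(p^j)$ prime to $p$ divides $A(p^j)$, and hence divides $C$. For large $j$, the $p$-part of
$B(p^j)$ is that of $B(0)$. Thus $B$ is bounded on an unbounded set, and so it is constant.
\end{proof}

We have no moduli space for a braid with negative crossings. However, the poles of $\HH_\alpha$
depend polynomially on the number of twists at each crossing, along arithmetic progressions. This
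leads to our main Theorem.

\begin{teo}\label{main}
For all $g\ge0$ and $k\ge1$, all braids $\beta_1,\ldots,\beta_k$ and all $\alpha$ we have
\[
\HH_\alpha\in\ZZ[z^2].
\]
Equivalently, the expansion of $z^2\Log\Omega$ in products of Schur functions has coefficients in
$\ZZ[z^2]$.
\end{teo}

\begin{proof}
By (1) of Lemma \ref{W}, together with (\ref{hook}) and (\ref{LRrule}), the coefficients of
$\Omega$ lie in $\ZZ((q))$ and their poles in $\CC^\times$ are roots of unity. The same is then
true of $\HH_\alpha$.

Let us show that there is no pole at a root of unity $\zeta$, say of order $r$. Let
$\HH^{(t)}_\alpha$ be the function attached to the braids $\beta_1(t),\ldots,\beta_k(t)$ of Lemma
\ref{W}, which have the same permutations as the $\beta_b$. Each coefficient of $\Log\Omega$ is a
polynomial with rational coefficients in finitely many $\psi_d([x^\gamma]\Omega)$. By (3) of Lemma
\ref{W} there are therefore finitely many $A_n\in\QQ(q)$ such that
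\[
\HH^{(t)}_\alpha=\sum_nA_n(q)\,q^{nt}\qquad\text{for all }t\in\ZZ.
\]
Put $q=\zeta\exp(\epsilon)$ and $t=rs$. Then $q^{nt}=\exp(nrs\epsilon)$, and so each coefficient
of the Laurent expansion of $\HH_\alpha^{(rs)}$ in $\epsilon$ is a polynomial in $s$. For large $s$
the braids $\beta_b(rs)$ are positive, and then the coefficients of the negative powers of
$\epsilon$ vanish by Proposition \ref{positive}. These polynomials are thus zero. Taking $s=0$ we
see that $\HH_\alpha$ is regular at $\zeta$. Hence
\[
\HH_\alpha\in\QQ[q^{\pm1}]\cap\ZZ((q))=\ZZ[q^{\pm1}].
\]

It remains to prove the symmetries. The substitution $q\mapsto-q$ multiplies $D_\lambda$ by
$(-1)^{|\lambda|}$ and $s_{\mu'}[X/z]$ by $(-1)^{|\mu|}$. By (2) of Lemma \ref{W}, it multiplies
the coefficient in $\Omega$ of a monomial of rank $N$ by
\[
(-1)^{kN+\sum_i(m_i-1)n_i+\sum_in_i}=(-1)^{2kN}=1.
\]
So $\Omega$, and with it $\Log\Omega$, depends only on $q^2$. The substitution $q\mapsto-q^{-1}$
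sends $D_\lambda$ to $D_{\lambda'}$ and $s_{\mu'}[X/z]$ to $s_\mu[X/z]$. By (2) of Lemma \ref{W} it
permutes the terms of $\Omega$. Combining the two, we find that $\Omega$ is fixed by
$q\mapsto q^{-1}$. This substitution commutes with the $\psi_d$ and therefore fixes $\HH_\alpha$.
The Theorem is proved.
\end{proof}

In particular, the point counts of Theorem \ref{count} are palindromic Laurent polynomials in
$|\FF|$ that do not depend on the generic $\eta$.

\medskip
We are now ready to prove the framed conjecture of Labastida, Mari\~no, Ooguri and Vafa.

\begin{teo}\label{lmov}
Let $\Lk$ be any framed oriented link in $S^3$. Then there are integers
$\mathsf N_{\vec\mu,j,n}$, almost all zero for each $\vec\mu$, such that
\[
\Log Z_\Lk=\sum_{\vec\mu}\ \sum_{j\ge0}\ \sum_{n\in\ZZ}\mathsf N_{\vec\mu,j,n}\,z^{2j-2}a^n
\prod_is_{\mu^i}[zX_i],
\]
where $s_\mu[zX]$ is obtained from $s_\mu$ by $p_n\mapsto\{n\}p_n(X)$.
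\end{teo}

\begin{proof}
Write $\Lk$ as the closure of a braid $\beta$ with the blackboard framing. We apply Theorem
\ref{main} with $g=0$ and $k=2$, taking for $\beta_1$ the braid $\beta$ and for $\beta_2$ the
trivial braid on one strand, with alphabet $Y$. Then
\[
\Omega=\sum_{\lambda,\vec\mu}W_{\lambda,\vec\mu}(\beta;q)\,s_{\lambda'}[Y/z]
\prod_is_{(\mu^i)'}[X_i/z].
\]
Consider the substitution $p_n(Y)\mapsto a^{-n}-a^n$, $p_n(X_i)\mapsto-p_n(X_i)$. It is well
defined on our series, since the degree in $Y$ is determined by the degrees in the $X_i$. It
commutes with the $\psi_d$, and it takes integral symmetric functions to symmetric functions over
$\ZZ[a^{\pm1}]$. By (\ref{hook}) it sends $\Omega$ to
\[
\sum_{\lambda,\vec\mu}(-1)^{|\lambda|+\sum_i|\mu^i|}\,W_{\lambda,\vec\mu}(\beta;q)\,
s_\lambda\big[(a-a^{-1})/z\big]\prod_is_{\mu^i}[X_i/z].
\]
Here $|\lambda|=\sum_im_i|\mu^i|$. The framing $w_i$ is the signed number of self-crossings of the
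component $i$, and so $w_i\equiv m_i+1\pmod2$. The sign is therefore the one in (\ref{Z}), and by
(\ref{homfly}) the series is $Z_\Lk[X/z]$. We conclude that $z^2\Log Z_\Lk[X/z]$ has Schur
coefficients in $\ZZ[z^2,a^{\pm1}]$. Substituting $zX_i$ for $X_i$, which again commutes with the
$\psi_d$, we get the Theorem.
\end{proof}

\section{Congruences for the coloured HOMFLYPT invariants}

In this last section we derive the conjectures of \cite{CLPZ}. Let $\Lk$ be a framed link with set
of components $I$, and let $w(\Lk):=\sum_iw_i$. Modulo $2$ this is the number of crossings of any
diagram of $\Lk$ with the blackboard framing. Decorating every component by the power sum $p_n$, we
define
\[
\check Z_n(\Lk):=\{n\}^{|I|}\sum_{\vec\mu}\Pc_{\vec\mu}(\Lk)\prod_{i\in I}\langle s_{\mu^i},p_n\rangle,
\]
where $\langle\ ,\ \rangle$ is the Hall inner product. Thus $\check Z_1=z^{|I|}\Pc$. (In
\cite{CLPZ} the meanings of $[n]$ and $\{n\}$ are interchanged.)

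\begin{coro}\label{cong}
Let $\ell$ be a prime. Then $\check Z_\ell(\Lk)\in\ZZ[z^2,a^{\pm1}]$, and the following congruences
hold in this ring.
\begin{itemize}
\item[(1)] $\check Z_\ell(\Lk)\equiv(-1)^{(\ell-1)w(\Lk)}\,\psi_\ell(\check Z_1(\Lk))$ modulo
$[\ell]^2$.
\item[(2)] If $(\Lk_+,\Lk_-,\Lk_0)$ is a skein triple at a crossing of a component with itself, then
\[
\check Z_\ell(\Lk_+)-\check Z_\ell(\Lk_-)\equiv(-1)^{\ell-1}\check Z_\ell(\Lk_0)\pmod{[\ell]^2}.
\]
\item[(3)] If it is a skein triple at a crossing of two different components, then
\[
\check Z_\ell(\Lk_+)-\check Z_\ell(\Lk_-)\equiv(-1)^{\ell-1}\,\ell\,\{\ell\}^2\,\check Z_\ell(\Lk_0)
\pmod{[\ell]^2\{\ell\}^2}.
\]
\end{itemize}
\end{coro}

\begin{proof}
Put $Y_n(\Lk):=(-1)^{nw(\Lk)}\check Z_n(\Lk)$. For a nonempty $J\subseteq I$ let $\Lk_J$ be the
corresponding sublink and let $p_{n,J}:=\prod_{i\in J}p_n(X_i)$. In the basis of power sums, the
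coefficient of $p_{n,J}$ in $Z_\Lk$ is $(n\{n\})^{-|J|}Y_n(\Lk_J)$. Write its coefficient in
$\log Z_\Lk$ as $(n\{n\})^{-|J|}C_n(J)$. Then $C_n(J)$ depends only on $\Lk_J$, and
\begin{equation}\label{cumulant}
Y_n(\Lk)=\sum_A\prod_{J\in A}C_n(J),
\end{equation}
where $A$ runs over the set partitions of $I$. By Theorem \ref{lmov}, the coefficient of $p_{n,J}$
in $\Log Z_\Lk$ is $z^{-2}(\{n\}/n)^{|J|}F_n(J)$ for some $F_n(J)\in\ZZ[z^2,a^{\pm1}]$. From
$\log=\sum_d\frac1d\psi_d\Log$ we now get
\begin{equation}\label{Cl}
C_1(J)=z^{2|J|-2}F_1(J),\qquad
C_\ell(J)=\ell^{|J|-1}\psi_\ell(C_1(J))+[\ell]^2\{\ell\}^{2|J|-2}F_\ell(J).
\end{equation}
In particular $\check Z_\ell(\Lk)$ lies in $\ZZ[z^2,a^{\pm1}]$, and both $C_\ell(J)$ and
$\psi_\ell(C_1(J))$ are divisible by $\{\ell\}^{2|J|-2}$. Modulo $[\ell]^2$, only the partition
into singletons contributes to $Y_\ell$ and to $\psi_\ell(Y_1)$. By (\ref{Cl}) the two
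contributions are congruent, and this is (1).

In the situation of (2) we have $\check Z_1(\Lk_+)-\check Z_1(\Lk_-)=\check Z_1(\Lk_0)$. Since
$w(\Lk_0)\equiv w(\Lk_\pm)+1\pmod2$, statement (2) follows from (1).

In the situation of (3), let $i$ and $i'$ be the two components. The partitions that separate them
give the same terms in (\ref{cumulant}) for $\Lk_+$ and for $\Lk_-$. Each of the other partitions
contributes a multiple of $\{\ell\}^4$ to $Y_\ell$ and to $\psi_\ell(Y_1)$, except the one whose
blocks are $\{i,i'\}$ and singletons. Applying (\ref{Cl}) to that partition we get
\[
Y_\ell(\Lk_+)-Y_\ell(\Lk_-)\equiv\ell\,\psi_\ell\big(Y_1(\Lk_+)-Y_1(\Lk_-)\big)
\pmod{[\ell]^2\{\ell\}^2}.
\]
The skein relation gives $Y_1(\Lk_+)-Y_1(\Lk_-)=-z^2Y_1(\Lk_0)$. By (1), the right hand side is
therefore congruent to $-\ell\{\ell\}^2Y_\ell(\Lk_0)$. Multiplying by $(-1)^{\ell w(\Lk_+)}$ we
obtain (3).
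\end{proof}

\bigskip
{\small
\noindent The following conventions have been used.
\begin{itemize}
\item Plain Greek letters such as $\lambda$ and $\mu$ denote partitions. Bold ones such as $\bla$
denote multipartitions, indexed by the cuspidal representations.
\item An arrow, as in $\vec\mu$ and $\vec n$, denotes a family indexed by the components of a link.
The exception is $\vec y$, which is indexed by the crossings.
\item In sections 3 and 4, $q^2$ is the order of $\FF$. Elsewhere $q$ is an indeterminate.
\end{itemize}
}

\end{document}
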